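# The Erdős Matching Conjecture and its rainbow version hold for all $s\ge s_0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $s_0$ such that the Erdős Matching Conjecture holds for all $s\ge s_0$, all $k$ and all $n\ge (s+1)k$. We prove the same for the stronger rainbow conjecture of Aharoni–Howard and Huang–Loh–Sudakov. Previously the full range of $n$ was known only for the non-rainbow conjecture, and only for $s$ large in terms of $k$.

## 1. Introduction

A *rainbow matching* of families $\mathcal F_1,\dots,\mathcal F_r$ is a choice of pairwise disjoint sets $A_i\in\mathcal F_i$. The families are *cross-dependent* if they have no rainbow matching. Throughout, $r=s+1$ and
$$\mathrm{Cov}(n)=\binom nk-\binom{n-s}k,\qquad \mathrm{Cl}=\binom{rk-1}k .$$
These are the sizes of the *cover* (all $k$-sets meeting $[s]$) and the *clique* (all $k$-subsets of $[rk-1]$).

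Erdős [6] conjectured in 1965 that, for $n\ge rk$, a family in $\binom{[n]}k$ without $r$ pairwise disjoint members has size at most $\max\{\mathrm{Cov}(n),\mathrm{Cl}\}$. Aharoni and Howard [1] and Huang, Loh and Sudakov [13] conjectured the same bound for the smallest of $r$ cross-dependent families.

**Previous results.** Erdős's conjecture is known for $s=1$, for $k\le3$ and for $n=rk$ (see [5] for the history). The best general results are as follows.

* *Uniformly in $k$.* Frankl [8] proved it for $n\ge(2s+1)k-s$. Frankl and Kupavskii [10] proved it for $n\ge\frac53sk-\frac23s$ and $s$ above an absolute constant.
* *For $s$ large in terms of $k$.* After work of Kolupaev and Kupavskii [16] and of Cao, Liu and Zhang [4], Chi, Sun and Wang [5] proved it for all $n$ when $s\ge s_0(k)$.
* *The rainbow conjecture.* Frankl and Kupavskii [9] proved it for $n\ge12rk\log(e^2r)$. It is also known for $n\ge Csk$ with a large constant $C$ [15], for $n>3erk$ and $s>10^7$ [17], and for $n\ge 2rk$ and $s\ge s_0(k)$ [19].

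A full proof of Erdős's conjecture is claimed in the preprint [21]. The later papers [4, 5] treat the conjecture as open, and we do not use [21].

**Theorem 1.** *There is an absolute constant $s_0$ such that the following holds for all $s\ge s_0$, $k\ge1$ and $n\ge(s+1)k$. If $\mathcal F_1,\dots,\mathcal F_{s+1}\subset\binom{[n]}k$ are cross-dependent, then*
$$\min_i|\mathcal F_i|\le\max\left\{\binom nk-\binom{n-s}k,\ \binom{(s+1)k-1}k\right\}.$$

Taking all families equal gives Erdős's conjecture for $s\ge s_0$. Thus only finitely many values of $s$ remain for either conjecture. We do not settle these values, and our proof, which uses compactness, does not give an explicit $s_0$.

**Corollary 2.** *Let $r>s_0$, let $X$ be finite, and let $\mathcal U_1,\dots,\mathcal U_r\subset2^X$ each have $\frac1r$-biased measure greater than $1-(1-\frac1r)^{r-1}$. Then they have a rainbow matching.*

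*Proof.* Embed $X$ in $[n]$ with $n=r(k+1)$, and let $\mathcal F_i$ consist of the $k$-sets whose trace on $X$ lies in $\mathcal U_i$. As $k\to\infty$, the density of $\mathcal F_i$ tends to the measure of $\mathcal U_i$. The densities of the cover and the clique tend to $1-(1-\frac1r)^{r-1}$ and to the smaller number $(1-\frac1r)^{r+1}$. Apply Theorem 1. ∎

In fair division, Corollary 2 implies that the $1/e$-quantile share is feasible for any $r>s_0$ agents with monotone valuations. The union bound gives the $1/r$-quantile share for every $r$, so a constant quantile share is universally feasible. This was known conditionally on the rainbow conjecture [3]; see also [14].

**Method.** We build the matching one set at a time. Deleting a $k$-set changes the density of any family by a linear function of that set, up to an $L^2$-error $O(r^{-2})$ that is *independent of $k$*. A tail inequality for linear functions (§3) then lets us keep all relevant densities almost constant until few families remain (§5). A discrete Ehrhard-type inequality (§4) completes the matching. This works unless almost all families are close to the cover or almost all are close to the clique, and those cases are treated exactly in §§6–7.

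The link between matchings and tail inequalities comes from [2]. Spectral concentration was used for this problem in [10, 17].

Besides classical facts, we use one external theorem, and only for bounded $k$. For $k\ge2$, the function $(1+c/k)^k-(1-(1-c)/k)^k$ has derivative at least $1/e$ on $[0,1]$. It is less than $1$ at $c=0.4$ and at least $1$ at $c=0.5$. Let $c_k\in(0.4,0.5]$ be the point where it equals $1$, and put
$$d_k=\Big(1-\frac1{k+c_k}\Big)^k=1-\Big(\frac k{k+c_k}\Big)^k .$$
Then $0.3<d_k<1/e$, $d_k\to1/e$, and $c_k\to c_\infty=\log\frac e{e-1}=0.4586\ldots$. In particular $\inf c_k>0.4$.

**Theorem A** (Chi–Sun–Wang [5, Theorem 1.2]). *Let $k\ge2$ and $x=1/(k+c_k)$. Let $X_1,\dots,X_k\ge0$ be i.i.d. with mean at most $x$. Then $\mathbb P(\sum X_i<1)\ge d_k$. Equality holds only for the laws $(1-x)\delta_0+x\delta_1$ and $(1-kx)\delta_0+kx\delta_{1/k}$.*

## 2. Preliminaries

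All asymptotic estimates are uniform in $k$. For a function $h$ on $b$-sets, $\langle h\rangle_V$ is its average over the $b$-subsets of $V$. Families are identified with their indicators, so $\langle\mathcal F\rangle_V$ is the density of $\mathcal F$ on $V$. We write $w(A)=\sum_{x\in A}w_x$. The *link* of $x$ in $\mathcal F$ is $\{T: x\notin T,\ T\cup\{x\}\in\mathcal F\}$.

A family on an ordered set is *shifted* if it is closed under replacing an element of a member by a smaller element outside that member. Cross-dependent families can be made shifted while keeping their sizes and their cross-dependence [7, 13]. Restrictions and links of shifted families are shifted. Restricting a shifted family to an initial segment does not decrease its density.

The first lemma is a version of Hájek's coupling.

**Lemma 3.** *Let $v_1,\dots,v_k$ be independent uniform elements of an $N$-set $V$. Extend $\{v_1,\dots,v_k\}$ uniformly at random to a $k$-set $A$. Then $A$ is uniform, and if $w(V)=0$, then*
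$$\mathbb E\Big(w(A)-\sum_iw_{v_i}\Big)^2=\frac{k-1}{N-1}\cdot\frac kN\sum_xw_x^2 .$$
*In particular, if $N=\Omega(rk)$ and $|Y|=O(r)$, then $|A\cap Y|=|\{i:v_i\in Y\}|$ with probability $1-O(1/r)$.*

*Proof.* Let $N_x=|\{i:v_i=x\}|$. The variables $\xi_x=1_A(x)-N_x$ are exchangeable and sum to zero. So the left side equals $\sum w_x^2\cdot\mathbb E\sum\xi_x^2/(N-1)$. Also $\sum\xi_x^2=\sum N_x(N_x-1)$, which has mean $k(k-1)/N$. For the last assertion take $w=1_Y-|Y|/N$. ∎

**Lemma 4.** *Let $|V|=N$, $m\ge4$ and $1\le a,b\le N/m$. Let $h:\binom Vb\to[0,1]$ have variance $v$, and let $A$ be a uniform $a$-subset of $V$. Put*
$$X=\langle h\rangle_{V\setminus A}-\langle h\rangle_V,\qquad w_x=\langle h\rangle_{V\setminus\{x\}}-\langle h\rangle_V .$$
*Then $w(V)=0$, $|w_x|\le1/m$, and:*

1. *$\mathbb EX^2$ and $\mathbb Ew(A)^2$ are $O(v/m^2)$, and $\mathbb E(X-w(A))^2=O(v/m^4)$.*
2. *$\mathbb P(|X|>\theta)=O(v/(\theta m)^4)$ for $0<\theta\le1$.*
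3. *Suppose that, for each $x$, the average of $h$ over the sets containing $x$ is at most $\tau\le 1$. Then $\mathbb EX^2=O\big((\tau^{1/3}+m^{-2})\langle h\rangle_V/m^2\big)$.*

*Proof.* Averaging gives $w(V)=0$. The bound on $w_x$ follows from
$$w_x=\tfrac bN\big(\langle h\rangle_{V\setminus\{x\}}-\mathbb E[h(B)\mid x\in B]\big).\tag{1}$$

The space of functions on $b$-sets is the orthogonal sum of the eigenspaces $\mathcal H_0,\dots,\mathcal H_b$ of the Johnson scheme. The space $\mathcal H_j$ is spanned by the functions
$$\chi(B)=\prod_{l\le j}\big(1_B(x_l)-1_B(y_l)\big),\tag{2}$$
where the $2j$ points are distinct. The operator $Kh(A)=\langle h\rangle_{V\setminus A}$ sends $\chi$ to $(-1)^j\frac{(b)_j}{(N-a)_j}\chi$, where $(b)_j$ is the falling factorial. Its adjoint is the same operator with $a$ and $b$ exchanged. Hence $K$ has norm at most $(m-1)^{-j}$ on $\mathcal H_j$, and vanishes there if $j>a$.

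Let $h_1$ be the component of $h$ in $\mathcal H_1$. The case $a=1$ shows that $h_1(B)=-\frac{N-1}bw(B)$. Therefore $Kh_1(A)=\frac{N-1}{N-a}w(A)$, and part 1 follows.

Hoeffding's comparison with sampling with replacement [12] shows that, whenever $u(V)=0$,
$$\mathbb Eu(A)^4=O\big(\sigma^4+\sigma^2\max_xu_x^2\big),\qquad\text{where }\sigma^2=\mathbb Eu(A)^2.\tag{3}$$
Thus $\mathbb Ew(A)^4=O(v/m^4)$. Markov's inequality for $w(A)$ and for $X-w(A)$ gives part 2.

For part 3, let $W=\mathbb Eh_1^2\le\langle h\rangle_V\le\tau$. By (1), the coefficients of $h_1$ are $O(\tau)$, so (3) gives $\mathbb Eh_1^4=O(\tau W)$. By Hölder's inequality, $W=\mathbb E\,hh_1\le\langle h\rangle_V^{3/4}\,O(\tau W)^{1/4}$. Hence $W=O(\tau^{1/3}\langle h\rangle_V)$. Finally, $\mathbb EX^2=O(W/m^2+v/m^4)$ and $v\le\langle h\rangle_V$. ∎

## 3. Stability in Theorem A, uniformly in $k$

Call $S=\sum z_i$ *admissible* if the $z_i$ are finitely many independent, finitely valued random variables with $z_i\le\mathbb Ez_i+1$.

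The next lemma is the cap-move argument of Ling [18] and Han–Nie [11]; see also [20]. We include a proof of the form we need.

**Lemma 5.** *Let $S$ be admissible, and let $D=\{S>t\}$ have probability $P>0$. Put $\rho=\mathbb E[S-t\mid D]$ and $b=\mathbb E[S\mid D]-\mathbb ES$. If $\rho>1$, then $P\ge(1-1/\rho)^b$.*

*Proof.* Induct on the total size of the supports. The case of constant $S$ is trivial. Put $\psi_i(v)=\mathbb E[(S-t-\rho)1_D\mid z_i=v]$. Then $\mathbb E\psi_i(z_i)=0$ and $\sum_i\mathrm{Cov}(z_i,\psi_i(z_i))=P\,\mathrm{Var}(S\mid D)\ge0$. Choose a nonconstant $z=z_i$ whose term is nonnegative, and write $\psi=\psi_i$.

We claim that some nonminimal value $a$ of $z$ satisfies
$$\mathbb E\psi(\max(z,a))=\mathbb P(z\le a)\big(\psi(a)-\mathbb E[\psi(z)\mid z\le a]\big)\ge0 .$$
Otherwise the averages $\mathbb E[\psi(z)\mid z\le a]$ decrease strictly to $0$ along the support. Then $\mathrm{Cov}(z,\psi(z))=-\int\mathbb E[\psi(z);z\le a]\,da<0$, a contradiction.

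Replace $z$ by $\max(z,a)$, and mark the new quantities with primes. Then $S'$ is admissible, $P'\ge P$, $\rho'\ge\rho$, and $\mu:=\mathbb E(S'-S)\le1$. The difference $S'-S$ is nonincreasing in $z$, while $\mathbb P(D'\mid z)$ is nondecreasing. Hence
$$P\rho\ge\mathbb E[S-t;D']\ge P'(\rho'-\mu).$$
With $\Delta=b-b'=\rho-\rho'+\mu\le1$, this reads $P\ge P'(1-\Delta/\rho)$, which also forces $\Delta\ge0$. Since $1-\Delta/\rho\ge(1-1/\rho)^\Delta$, induction finishes the proof. ∎

The next inequality uses the whole conditional distribution of $S$. Its first step is related to the exchange inequalities of [24].

**Lemma 6.** *If $S$ is admissible, $\mathbb ES=0$ and $P=\mathbb P(S>t)>0$, then*
$$\log\frac1P\le\mathbb E[S;S>t]\int_0^\infty\frac{d\lambda}{\mathbb E[e^{\lambda(S-t-1)};S>t]} .$$

*Proof.* We first show that every admissible sum satisfies
$$\mathrm{Cov}(S,(S-t)_+)\le\mathbb P(S>t)\,\mathrm{Var}\,S+\mathrm{Cov}(S,1_{S>t}).\tag{4}$$
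We may center the summands. Fix one of them, $z\le1$. Let $z'$ be an independent copy, and put $p(v)=\mathbb P(S>t\mid z=v)$. Since $x_+-(x-\delta)_+\le\delta1_{x>0}$ for $\delta\ge0$,
$$\mathrm{Cov}(z,(S-t)_+)\le\mathbb E[(z-z')_+^2\,p(z)] .$$
It suffices to bound the right side by $\mathbb Ez^2\,\mathbb Ep(z)+\mathbb Ezp(z)$ and then sum over the summands.

As $p$ is nonnegative and nondecreasing, we may take $p=1_{z>a}$. Put $q=\mathbb P(z>a)$ and $m_j=\mathbb E[z^j;z>a]$. Splitting according to whether $z'\le a$ gives
$$\mathbb E[(z-z')_+^2;z>a]=q\,\mathbb Ez^2+(1-q)m_2+m_1^2 .$$
So we need $(1-q)m_2+m_1^2\le m_1$, which is trivial if $q=1$. Otherwise let $\ell=m_1/(1-q)=-\mathbb E[z\mid z\le a]$. On $\{z>a\}$ we have $(1-z)(z+\ell)\ge0$. Integrating over this event gives the required inequality, and (4) follows.

Now tilt the probability measure by $e^{\lambda S}$, with $\lambda\ge0$. The summands stay independent and their means increase, so $S$ stays admissible. Let $u(\lambda)=\log\mathbb P_\lambda(S>t)$ and $\rho(\lambda)=\mathbb E_\lambda[S-t\mid S>t]$. Then
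$$u'=\mathbb E_\lambda[S\mid S>t]-\mathbb E_\lambda S,\qquad u''=\mathrm{Var}_\lambda(S\mid S>t)-\mathrm{Var}_\lambda S .$$
After division by $\mathbb P_\lambda(S>t)$, inequality (4) for the tilted measure becomes $u''+(\rho-1)u'\le0$.

Let $Q(\lambda)$ be the denominator in the statement. Since $Q'/Q=\rho-1$, the product $u'Q$ is nonincreasing. Thus $u'(\lambda)\le\mathbb E[S;S>t]/Q(\lambda)$. Integrate, using $u(\infty)=0$. ∎

**Lemma 7.** *Let $S_n$ be admissible sums of mean zero. Suppose that $S_n\to S$ in distribution and $\mathbb E(S_n)_+\to\omega\in(0,\infty)$. If $N$ is an independent Poisson variable of mean $c_\infty$, then $\mathbb P(S+N>0)>1/e$.*

*Proof.* Put $P_j=\mathbb P(S>-j)$ and $p_j=\mathbb P(N=j)$. Note that $1-p_0=1/e$ and $1-p_0-p_1>0.0779$. Suppose, for a contradiction, that $\sum p_jP_j\le1/e$.

Apply Lemmas 5 and 6 to $S_n$ at the thresholds $\theta_n-j$, with $\theta_n\downarrow0$ sufficiently slowly, and pass to the limit. Lemma 5 gives $P_0>0$, since otherwise its lower bound would tend to $1/e$. With $\rho=\omega/P_0$, it also gives
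$$P_0\ge(1-1/\rho)^\rho\quad\text{if }\rho>1.\tag{5}$$
Put $X_j=P_j/P_0-1$ and $y_j=-\mathbb E[S\mid -j<S\le0]$, with $y_j=0$ if $X_j=0$. Use Lemma 6, applying Jensen's inequality separately above and below $\theta_n$. For $j=1,2$ this gives
$$\log\frac1{P_j}\le(\rho-X_jy_j)\int_0^\infty\frac{e^{-(j-1)\lambda}\,d\lambda}{e^{\lambda\rho}+X_je^{-\lambda y_j}} .\tag{6}$$

Inequality (6) remains true if we increase $\rho$, or decrease $y_j$ to a nonnegative value. To see this, let $b=(\rho-X_jy_j)/(1+X_j)\ge0$. For $b>0$, the right side equals
$$\int_0^\infty\frac{e^{-x(1+(j-1)/b)}}{M(x(\rho+y_j)/b)}\,dx ,$$
where $M$ is the moment generating function of a centered Bernoulli variable with parameter $1/(1+X_j)$. The function $M$ is nondecreasing on $[0,\infty)$, and our changes do not increase $1/b$ or $(\rho+y_j)/b$.

Taking $y_2=0$ gives $\log(1/P_2)\le\rho/(\rho+1)$, so $P_2>1/e$. Therefore $P_0<1/e$. Also $\sum_{j\ge1}(1-P_j)\le\mathbb ES_-\le\omega=\rho P_0$, so
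$$\sum p_jP_j\ge1/e+p_0P_0(1-c_\infty\rho).$$
Hence $\rho>2$.

Define
$$L(x)=\frac{\log(1+x)}x,\qquad H(x)=(1+x)L(x)=1+\int_0^1\log(1+xv)\,dv,$$
and choose $t>0$ with $H(t)=\log(1/P_0)$. The function $H$ is increasing. By (5), $\rho\le1+1/t$, so $t<1$. Inequality (6) with $j=1$ and $y_1=0$ says that $H(t)\le H(X_1)$. We may therefore write
$$X_1=t(1+\alpha),\qquad X_2=t(1+\alpha+\beta),\qquad\alpha,\beta\ge0 .$$

Jensen's inequality gives $H(t)-1\le\log(1+t/2)$, that is, $1/e\le P_0(1+t/2)$. So our supposition implies $(1+\alpha)/e+0.0779\beta\le1/2$, and hence
$$\beta+4.7\alpha<1.7.\tag{7}$$

Now use (6) with $j=2$. Replace $\rho$ by $1+1/t$, and replace $y_2$ by its lower bound $t\beta/X_2\le1$. Since $e^{\lambda(1-y_2)}\ge1$, we get
$$H(t)-\log(1+X_2)\le\frac{1+1/t-t\beta}{2+1/t}\,L(X_2).$$
Equivalently,
$$\frac{1+t\beta}{1+2t}\,tL(X_2)\le H(X_2)-H(t).\tag{8}$$

On the other hand, for $1\le a\le2.7$,
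$$H(at)-H(t)\le\tfrac9{17}(a-1)\,tL(at).\tag{9}$$
Indeed, with $x=at$, inequality (9) asserts that
$$\Phi(x)=(a+x)\log(1+x/a)-\Big(1+x-\frac{9(a-1)}{17a}x\Big)\log(1+x)\ge0 .$$
We have $\Phi(0)=\Phi'(0)=0$ and
$$(a+x)(1+x)^2\Phi''(x)=\frac{a-1}{17}\Big(1+\Big(\frac{18}a-8\Big)x+\frac9ax^2\Big)\ge\frac{a-1}{17}\Big(1-\frac43x+\frac{10}3x^2\Big)\ge0 .$$

Since $t<1$ and $\beta<2$, we have $(1+t\beta)/(1+2t)\ge(1+\beta)/3$. Combining (8) and (9) with $a=1+\alpha+\beta$ gives $(1+\beta)/3\le\frac9{17}(\alpha+\beta)$. This means $\beta+2.7\alpha\ge1.7$, contradicting (7). ∎

Let $U_1,\dots,U_k$ be independent and uniform on $[0,1]$. The events
$$\mathcal E_1=\Big\{\text{all }U_i>\tfrac1{k+c_k}\Big\},\qquad\mathcal E_2=\Big\{\text{some }U_i>\tfrac k{k+c_k}\Big\}$$
both have probability $d_k$.

**Proposition 8.** *For every $\varepsilon>0$ there is $\eta>0$ such that the following holds for all $k\ge2$. Let $z$ be a nondecreasing step function on $[0,1]$ with maximum $\gamma>0$ and $\int z\ge\gamma(c_k-\eta)/(k+c_k)$. Put $Z=\sum_iz(U_i)$ and $\sigma=\mathbb EZ_+$. Then:*

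*(a) $\mathbb P(Z>-\varepsilon\sigma)\ge d_k+\eta$;*

*(b) either $\mathbb P(Z>\eta\sigma)\ge d_k+\eta$, or $\mathbb P(\mathcal E_j\cap\{Z\le\eta\sigma\})\le\varepsilon$ for some $j\in\{1,2\}$.*

*Proof.* Take a sequence of pairs $(k,z)$ satisfying the hypothesis with $\eta\to0$. It suffices to show that, along a subsequence, (a) and (b) hold with some fixed positive constant in place of $\eta$. We pass to subsequences freely. Normalize so that $\sigma=1$. Then $\mathbb EZ\le1$ gives $\gamma=O(1)$.

**Fixed $k$.** By Helly's selection theorem, $z$ converges almost everywhere and $\gamma$ converges. The limits satisfy $\mathbb EZ_+=1$, so $\gamma>0$. By Fatou's lemma they satisfy $\int z\ge\gamma c_k/(k+c_k)$.

Apply Theorem A to $X_i=(\gamma-z(U_i))/(k\gamma)$. If the limit has $\mathbb P(Z>0)>d_k$, we are done. Otherwise the limit $Z$ equals
$$k\gamma\big(1-|\{i:U_i\le\tfrac1{k+c_k}\}|\big)\qquad\text{or}\qquad\gamma\,|\{i:U_i>\tfrac k{k+c_k}\}| .$$
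Each of these has an atom at $0$, and is at least $\gamma$ on $\mathcal E_1$ or $\mathcal E_2$ respectively. So (a) and (b) follow.

**The case $k\to\infty$.** We use a decomposition similar to one in [5]. Call $i$ *outer* if $U_i>u_0:=k/(k+c_k)$. The number $N$ of outer indices tends in distribution to a Poisson variable of mean $c_\infty$.

Put $\xi_i=z(U_i)$ for non-outer $i$. For outer $i$, let $\xi_i$ be the value of $z$ at a fresh uniform point of $[0,u_0]$. The $\xi_i$ are i.i.d. and independent of the set of outer indices. Let
$$\mu=\mathbb E\xi_1,\qquad S=\sum_i(\xi_i-\mu),\qquad g=\operatorname{ess\,sup}\xi_1-\mu .$$
The hypothesis and monotonicity give $-\eta\gamma\le k\mu\le1$ and $Z\ge S+k\mu$. Hence $\mathbb E|S|=O(1)$. The Marcinkiewicz–Zygmund inequality then gives $\mathbb E|\xi_1-\mu|=O(k^{-1/2})$. Consequently, with errors tending to zero in $L^1$,
$$Z=S+k\mu+\sum_{i\text{ outer}}z(U_i)+o(1)\ \ge\ S+k\mu+gN-o(1).\tag{10}$$
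We may assume that $k\mu$ and $g$ converge, that $\mathbb ES_+\to\omega$, and that $S\to S_\infty$ in distribution.

*Case 1: $\omega=0$.* Then $S\to0$ in $L^1$. If $\lim k\mu>0$, then (10) proves (a) and (b). Otherwise the hypothesis gives $k\int_{u_0}^1(\gamma-z)\to0$. So $Z=\gamma N+o(1)$ in $L^1$, and $\gamma\to1/c_\infty$. Thus (a) holds, and (b) holds with $j=2$.

*Case 2: $\omega>0$ and $\lim g>0$.* Apply Lemma 7 to $S/g$. Together with (10), it gives (a) and the first alternative in (b).

*Case 3: $\omega>0$ and $g\to0$.* Write $P=\mathbb P(S>t)$ and $b=\mathbb E[S\mid S>t]$. For $0<P<1$, Lemma 6 applied to $S/g$ gives
$$\log\frac1P\le\int_0^\infty\frac{e^{-x(1-(t+g)/b)}}{M(x)}\,dx,\qquad M(x)=\mathbb E[e^{x(S/b-1)}\mid S>t].\tag{11}$$
Here $M\ge1$, and $M$ is nondecreasing on $[0,\infty)$.

For $t=-\varepsilon/2$ we get $\log(1/P)\le b/(b+\varepsilon/3)$. So $P>1/e$, whence $b\le\mathbb ES_+/P\le3$. Thus $P$ exceeds $1/e$ by a fixed amount, and (a) follows from (10).

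For (b) we may assume that $\mathbb P(S_\infty>0)\le1/e$. Let $t\downarrow0$ slowly, so that $P\to\mathbb P(S_\infty>0)$. Since $b\ge\omega-o(1)$, inequality (11) forces $P\to1/e$ and $M(1)\to1$. Hence, conditionally on $S>t$, we have $S/b\to1$ in probability. So $S_\infty$ has an atom of mass $1/e$ at $b_*=e\omega$, and no other mass on $(0,\infty)$.

The law of $S_\infty$ is infinitely divisible. Since it has an atom, it is a translate of a compound Poisson law [22, §27]. Since it is bounded above, its jumps are negative and the translation is $b_*$. It follows that its Lévy measure has total mass $1$ and is supported on $(-\infty,-b_*]$.

Call $i$ *low* if $\xi_i-\mu<-b_*/2$. The classical convergence criterion for triangular arrays gives $k\,\mathbb P(1\text{ is low})\to1$. Moreover,
$$\mathbb P(S>3b_*/4,\ \text{some }i\text{ is low})\le k\,\mathbb P(1\text{ is low})\,\mathbb P\Big(\sum_{i\ge2}(\xi_i-\mu)>5b_*/4\Big)\to0 .$$
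The events $\{S>3b_*/4\}$ and $\{\text{no }i\text{ is low}\}$ both have probability $1/e+o(1)$, so they agree up to probability $o(1)$. Since $z$ is monotone, the second event agrees with $\mathcal E_1$ up to probability $o(1)$. By (10), (b) holds with $j=1$. ∎

## 4. Almost disjoint representatives

The next lemma is inspired by the Borell–Ehrhard inequality and its proof through a game [23]. The point is that $B$ does not depend on $k$, and that $0.631<1-1/e$.

**Lemma 9.** *There are absolute constants $B$ and $m_0$ with the following property. Let $m\ge m_0$ and $|V|=mk$, and let $\mathcal F_1,\dots,\mathcal F_m\subset\binom Vk$ have densities at least $0.631$. Then there are $A_i\in\mathcal F_i$ with $|\bigcup A_i|\ge mk-Bm$.*

*Proof.* **Passing to transversals.** Partition $V$ at random into $k$ blocks of size $m$. Let $A,A'$ be independent uniform transversals of the partition. The operator $f\mapsto\mathbb E[f(A')\mid A]$ commutes with permutations of $V$, so it acts on $\mathcal H_j$ by a scalar $\lambda_j$.

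Evaluate this operator on (2) at a set with $\chi(A)=1$. Each point lies in $A'$ with probability $1/m$, and any $j$ points do so with probability at most $m^{-j}$. Hence $\lambda_1=0$ and $|\lambda_j|\le(2/m)^j$. The proportion of transversals lying in $\mathcal F_i$ therefore has variance at most $4/m^2$. By Chebyshev's inequality and a union bound, some partition makes all $m$ proportions at least $0.63$. Fix such a partition.

**A potential.** Put $\varphi(d)=\log\frac{d+1/8}{1-d}$, with $\varphi(1)=\infty$. Its inverse is $g(y)=\frac{e^y-1/8}{e^y+1}$, which satisfies $g''/g'=-\tanh(y/2)$ and $|g'''/g'|\le1$.

Let $\tau$ be a small absolute constant. If $W$ has mean $0$, variance $v$ and $|W|\le\tau$, then Taylor's formula gives, uniformly in $u$,
$$\varphi(\mathbb Eg(u+W))=u-\tfrac v2\tanh(u/2)+O(\tau v).\tag{12}$$
We also use $\varphi(0.37)<-0.24$ and
$$\tanh(y/2)\le0.4y+0.07\qquad(y\ge-2.1).\tag{13}$$
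On $[-2.1,0]$, inequality (13) follows by convexity from its endpoints. On $[0,\infty)$, the maximum of $\tanh(y/2)-0.4y$ occurs where $\tanh(y/2)=1/\sqrt5$, and it is less than $0.063$.

**Building the sets.** We choose the elements of $A_1,\dots,A_m$ block by block. Let $f_i$ be the probability that a uniform completion of the current $A_i$ is not in $\mathcal F_i$. Initially $\sum\varphi(f_i)\le-0.24m$, and we shall maintain this.

For $x$ in the next block, let $f_i(x)$ be the new value of $f_i$ if $A_i$ receives $x$. Put
$$c_{ix}=\min\{\varphi(f_i(x)),\ \tau+\min_y\varphi(f_i(y))\}.$$
These numbers are finite and at least $-\log8$. By duality for the assignment problem, there are a bijection $\pi$ from $[m]$ to the block and real numbers $u_i,w_x$ such that $u_i+w_x\le c_{ix}$, with equality when $x=\pi(i)$. We may assume that $\sum w_x=0$.

For $x=\pi(i)$ and any $y$, we have $w_y-w_x\le c_{iy}-c_{ix}\le\tau$. Thus $|w_x|\le\tau$ for all $x$, and $u_i\ge-2.1$. Let $W=w_x$ for a uniform $x$. Since $f_i$ is the average of the $f_i(x)$, we have $f_i\ge\mathbb Eg(u_i+W)$.

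By (12), $\sum u_i\le(-0.24+O(\tau^2))m$. By (13), $\sum\tanh(u_i/2)\le-0.02m$. Using (12) once more, for small $\tau$ we get
$$\sum_i\varphi(f_i)\ge\sum_iu_i=\sum_ic_{i\pi(i)} .$$

Give $\pi(i)$ to $A_i$ if $c_{i\pi(i)}=\varphi(f_i(\pi(i)))$. Otherwise give it an element minimizing $f_i(y)$, and call this a *deviation*. Then $\sum\varphi(f_i)+\tau\cdot\#\{\text{deviations}\}$ never increases.

At the end each $f_i$ is $0$ or $1$ and the potential is finite, so $A_i\in\mathcal F_i$ for all $i$. There are at most $m(\log8)/\tau$ deviations, and each leaves at most one point uncovered. ∎

## 5. Stability for cross-dependent families

Let $E_1$ and $E_2$ be the complements in $\binom{[n]}k$ of the cover and the clique. If $n=(k+c_k+o(1))r$, then both have density $d_k+o(1)$ by Lemma 3.

**Proposition 10.** *Fix $\varepsilon>0$. Let $r\to\infty$, $k=k(r)\ge2$ and $n=(k+c_k+o(1))r$. Let $\mathcal F_1,\dots,\mathcal F_r\subset\binom{[n]}k$ be shifted, with densities at least $1-d_k-o(1)$. Suppose that both sets*
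$$I_j=\{i:\langle\mathcal F_i\cap E_j\rangle_{[n]}\ge\varepsilon\},\qquad j=1,2,$$
*have size at least $\varepsilon r$. Then, for large $r$, there is a rainbow matching.*

*Proof.* Let $\eta_1$ be given by Proposition 8 for $\varepsilon/2$, and let $\eta_2$ be given by it for $\varepsilon\eta_1/2$. Put
$$\eta=\min(\eta_1,\eta_2,\varepsilon/2),\qquad\zeta=\min(\eta/20,10^{-4}),\qquad\delta=\zeta/(3B).$$
Reserve the first $\lfloor\zeta r\rfloor$ vertices, and let $R_0$ be the set of remaining vertices. This changes each density by at most $\zeta$. Put $c=(|R_0|-rk)/r=c_k-\zeta+o(1)$.

**The process.** We maintain a set $R$ of unused vertices and a set $I$ of unserved indices, starting from $R_0$ and $[r]$. Each step is one of the following.

* With probability $c/(1+c)$, discard one vertex of $R$.
* Otherwise, pick a uniform $i\in I$ and choose $A_i\in\mathcal F_i$ inside $R$. Remove $i$ from $I$ and $A_i$ from $R$.

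The choices of the vertex and the set are specified below. The process ends when $|I|=\lceil\delta r\rceil$. The coin flips and the order of the indices can be generated in advance. With probability $1-o(1)$ there are at most $2r$ steps, and throughout
$$|R|\ge k|I|,\qquad|I\cap I_j|\ge\varepsilon|I|/2\quad(j=1,2).\tag{14}$$

The *tests* are the $O(r)$ families $\mathcal F_i$, $E_j$, $\mathcal F_i\cap E_j$ and their complements. Put $\Delta_h=\langle h\rangle_R-\langle h\rangle_{R_0}$. A state is *good* if (14) holds and $|\Delta_h|\le\zeta$ for every test $h$.

**Claim.** *In a good state, let $h:\binom Rk\to[0,1]$ be arbitrary. We can specify the next step so that the expected change of $\langle h\rangle_R$ is at most $o(1/r)$. Moreover, each $A_i$ is drawn uniformly from a subfamily of $\mathcal F_i$ of density at least $\eta/2$ on $R$.*

*Proof of the claim.* Put $W_x=r(\langle h\rangle_{R\setminus\{x\}}-\langle h\rangle_R)$ and $\gamma=-\min W_x$. The vertex to be discarded is one with $W_x=-\gamma$. By Lemma 4(1), the expected change is
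$$\frac1{(1+c)r}\Big(-c\gamma+\frac1{|I|}\sum_{i\in I}\mathbb EW(A_i)\Big)+O(r^{-2}).$$
So it suffices to find numbers $t_i$ with $\sum_{i\in I}t_i\ge0$ such that each family
$$\{A\in\mathcal F_i:\ A\subset R,\ W(A)\le c\gamma-t_i+o(1)\}\tag{15}$$
has density at least $\eta/2$ on $R$. This is trivial if $\gamma=0$.

Since $\mathcal F_i$ is shifted, exchanging weights $W_x<W_y$ with $x<y$ cannot increase the size of (15). We may therefore assume that $W$ is nonincreasing.

Let $v_l$ be the $\lceil U_l|R|\rceil$-th element of $R$, and couple $v_1,\dots,v_k$ to a uniform $k$-set $A$ by Lemma 3. Put $z(U_l)=c\gamma/k-W_{v_l}$. Then $z$ is nondecreasing and $\int z/\max z=c/(k+c)$, so Proposition 8 applies to $Z=\sum z(U_l)$. Write $\sigma=\mathbb EZ_+$.

By Lemma 4(1), $\frac k{|R|}\sum W_x^2=O(1)$. So Lemma 3 gives $Z=c\gamma-W(A)+O(r^{-1/2})$ in $L^2$.

On $R$, the family $E_1$ consists of the sets avoiding an initial segment of size $O(r)$. The family $E_2$ consists of the sets meeting a final segment of size $O(r)$. Their densities are within $2\zeta+o(1)$ of $d_k$. The corresponding events for $v_1,\dots,v_k$ contain or are contained in $\mathcal E_1$ and $\mathcal E_2$, respectively. Hence, by Lemma 3, the events $\{A\in E_j\}$ and $\mathcal E_j$ differ with probability at most $3\zeta$.

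By Proposition 8(a), every $i\in I$ satisfies
$$\mathbb P(A\in\mathcal F_i,\ Z>-\varepsilon\eta_1\sigma/2)\ge\eta-6\zeta .$$
By Proposition 8(b) and (14), at least $\varepsilon|I|/2$ indices $i\in I$ satisfy
$$\mathbb P(A\in\mathcal F_i,\ Z>\eta_1\sigma)\ge\eta-6\zeta .$$
In the first alternative of (b) this holds for all $i\in I$, and in the second it holds for all $i\in I\cap I_j$. Take $t_i=\eta_1\sigma$ for these indices and $t_i=-\varepsilon\eta_1\sigma/2$ for the others. This proves the claim.

**Keeping the state good.** Put $\lambda=r^{1/4}$ and $\Psi=\sum_he^{\lambda\Delta_h}$, summed over the tests. At each step apply the claim to the function $\Psi^{-1}\sum_he^{\lambda\Delta_h}h$. Stop early if the state is not good, or if some $\Delta_h$ changes by more than $1/\lambda$ in one step. In the latter case reset $\Psi$ to $0$.

By Lemma 4, the change in each $\Delta_h$ has conditional second moment $O(r^{-2})$. It exceeds $1/\lambda$ in absolute value with probability $O(r^{-3})$. So a reset occurs with probability $O(1/r)$ in total.

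We have $e^x\le1+x+x^2$ for $|x|\le1$, and $1+x+x^2>0$ for all $x$. Hence each step multiplies $\mathbb E\Psi$ by at most $1+o(\lambda/r)+O(\lambda^2/r^2)$. After at most $2r$ steps, $\mathbb E\Psi\le e^{o(\lambda)}$.

The tests are closed under complements, so $|\Delta_h|>\zeta$ without a reset would give $\Psi\ge e^{\zeta\lambda}$. By Markov's inequality, the process reaches its end in a good state with probability $1-o(1)$.

**Completion.** Now $m=\lceil\delta r\rceil$ families remain. Each has density at least $1-1/e-3\zeta>0.631$ on $R$, and therefore on the first $mk$ elements of $R$. Lemma 9 gives members with at most $Bm\le\lfloor\zeta r\rfloor$ repeated occurrences of vertices in total. Replace these occurrences by distinct reserved vertices. By shiftedness the sets stay in their families, and all $r$ sets are now disjoint. ∎

**Corollary 11.** *Let $m$ exceed an absolute constant, let $k\ge1$, and let $|V|\ge(k+0.4)m$. Any $m$ families in $\binom Vk$ with densities at least $0.9$ have a rainbow matching.*

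*Proof.* For $k=1$, choose greedily. For $k\ge2$, shift the families and change the number of vertices to $\lfloor(k+c_k)m\rfloor$. This is done by deleting final vertices or by appending at most $0.1m$ isolated vertices. The densities remain at least $0.81$. Since $d_k>0.3$, Proposition 10 applies with $\varepsilon=0.1$. ∎

## 6. Serving a few families without disturbing the others

In this section $|V|=mk$, where $m\to\infty$ need not be an integer, and $1\le t=o(m)$. A *test* is now any uniform family with set size between $1$ and $k+1$. Adding or deleting $o(m)$ vertices changes the density of a test by $o(1)$.

**Lemma 12.** *Successively remove from $V$ at most $t$ random sets of size $k$ or $k-1$. Suppose that, given the past, each is uniform on a family of density at least $\alpha$ on the current ground set. Fix $O(m)$ tests. Assume either that $\alpha=\Omega(t/m)$, or that $t=1$ and all tests have density $O(m\alpha)$. Then, with probability $1-o(1)$, all test densities stay within $o(1)$ of their initial values.*

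*Proof.* In both cases the variances of the tests have an upper bound $v$ with $v/\alpha=O(m/t)$. By Lemma 4, each increment of a test density has conditional second moment $O(1/(tm))$. It exceeds $m^{-1/4}$ in absolute value with probability $O(1/(tm^2))$. So, with probability $1-O(1/m)$, no increment is that large.

Replace any such increments by zero. For each test, the absolute conditional means then sum to $O(\sqrt{t/m})=o(1)$, and the conditional variances sum to $O(1/m)$. By Freedman's martingale inequality, the martingale part ever exceeds $m^{-1/8}$ in absolute value with probability $\exp(-\Omega(m^{1/8}))$. Take a union bound over the tests. ∎

**Lemma 13.** *Let $U$ consist of the first $t-1$ elements of $V$, and put $V'=V\setminus U$. Let $\mathcal G_1,\dots,\mathcal G_t\subset\binom Vk$ be shifted, each of size greater than $\binom{|V|}k-\binom{|V'|}k$. Put $\beta=\max_i\langle\mathcal G_i\rangle_{V'}$, and fix $O(m)$ tests of density $O(m\beta)$. Then there is a rainbow matching whose removal from $V$ changes every test density by $o(1)$.*

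*Proof.* For $k=1$ choose greedily. Let $k\ge2$. We work on $V'$ and restore the unused vertices of $U$ at the end.

Put $\beta_i=\langle\mathcal G_i\rangle_{V'}$. For $x\in U$, let $\ell_i(x)$ be the density on $V'$ of the link of $x$ in $\mathcal G_i$. By hypothesis, $\mathcal G_i$ has more members inside $V'$ than it has missing sets meeting $U$. Hence
$$m\beta_i>\sum_{x\in U}(1-\ell_i(x)).\tag{16}$$
In particular, the complements of these links have density $O(m\beta)$.

Fix a small absolute constant $\tau<1/2$. Call $x\in U$ *weak for $i$* if $\ell_i(x)<\tau$. The weak vertices form a final segment of $U$, of size $j_i$ say, and $m\beta_i>j_i/2$ by (16). Order the families so that $j_1\ge\dots\ge j_t$, breaking ties by decreasing $\beta_i$.

Let $u\ge1$ be least such that $u=t$ or $j_{u+1}<u$. Assign the first $t-u$ vertices of $U$ to the indices $i>u$, one each. No assigned vertex is weak for its index. Add the complements of the corresponding links to the tests.

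We first serve the indices $1,\dots,u$ inside $V'$.

*If $u=1$,* then $\beta_1\ge\min(\beta,1/(2m))$. So all tests have density $O(m\beta_1)$. Choose a uniform member of $\mathcal G_1$ inside $V'$ and apply Lemma 12.

*If $u\ge2$,* then $j_u\ge u-1$. So for each $i\le u$ we have $\beta_i>u/(4m)$, and the link $\mathcal L_i$ of the last vertex of $U$ has density less than $\tau$ on $V'$. Add the $\mathcal L_i$ to the tests. Put $\alpha=u/(5m)$, and choose subfamilies $\mathcal G_i'\subset\mathcal G_i\cap\binom{V'}k$ of density $(1+o(1))\alpha$.

For $i=1,\dots,u$ in turn, remove a uniform member of $\mathcal G_i'$ from the current ground set. Stop early if the density of some $\mathcal G_l'$ leaves $[\alpha/2,2\alpha]$, or if that of some $\mathcal L_l$ exceeds $2\tau$. By Lemma 12, with probability $1-o(1)$ all test densities change by $o(1)$. In particular, the second kind of stop then does not occur.

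Before a stop, shiftedness shows that every link of $\mathcal G_l'$ is contained in $\mathcal L_l$, and so has density at most $3\tau$. By Lemma 4(3), each increment in the density of $\mathcal G'_l$ has conditional second moment
$$\frac2\alpha\cdot O(\tau^{1/3}\alpha/m^2)=O(\tau^{1/3}/m^2),$$
with an absolute implied constant. The total drift is therefore $O(\tau^{1/6}u/m)\le\alpha/5$ for small $\tau$. By Doob's $L^2$ inequality, the martingale part ever exceeds $\alpha/5$ in absolute value with probability $O(\tau^{1/3}/u)$. A union bound over $l\le u$ shows that the first kind of stop has probability at most $1/2$. Hence some outcome serves $1,\dots,u$ and changes all test densities by $o(1)$.

Finally, for each $i>u$ in turn, remove a uniform available member of its assigned link, and add the assigned vertex to it. Lemma 12 with $\alpha=\tau/2$ shows that, with probability $1-o(1)$, these links keep density at least $\tau/2$ and all test densities change by $o(1)$. ∎

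## 7. Proof of Theorem 1

The case $k=1$ is immediate, so let $k\ge2$. We may assume that the families are shifted.

### Reduction to the critical value of $n$

Let $n_0$ be the least $n\ge rk$ with $\mathrm{Cov}(n)\ge\mathrm{Cl}$. By Lemma 3 and the derivative bound preceding the definition of $c_k$, we have $n_0=(k+c_k+o(1))r$, uniformly in $k$.

It suffices to treat $n\in\{n_0-1,n_0\}$. The case $n_0-1$ implies all smaller cases, since the bound is the same.

For larger $n$, suppose that a shifted $\mathcal F\subset\binom{[n+1]}k$ has at most $\mathrm{Cov}(n)$ members inside $[n]$. Then it misses at least $\binom{n-s}k$ subsets of $[n]$. By the Kruskal–Katona theorem, these sets contain at least $\binom{n-s}{k-1}$ sets $T$ of size $k-1$. By shiftedness, each $T\cup\{n+1\}$ is also missing, so $|\mathcal F|\le\mathrm{Cov}(n+1)$. Thus the theorem for $n\ge n_0$ implies it for $n+1$.

Suppose, then, that there are counterexamples with $r\to\infty$ and $n=(k+c_k+o(1))r$. So $|\mathcal F_i|>\max\{\mathrm{Cov}(n),\mathrm{Cl}\}$ for all $i$. By Proposition 10, along a subsequence there are $\varepsilon\to0$ and a fixed $j\in\{1,2\}$ such that $\langle\mathcal F_i\cap E_j\rangle_{[n]}<\varepsilon$ for all but at most $\varepsilon r$ indices. Call the remaining indices *exceptional*. We find a rainbow matching in both cases.

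### Case $j=1$: near the cover

Put $V'=[r,n]$, $\beta_i=\langle\mathcal F_i\rangle_{V'}$ and $t=\lceil\sqrt\varepsilon\,r\rceil$. Let $J$ consist of the $t$ indices with largest $\beta_i$. Then $\beta_i\le4\varepsilon$ for $i\notin J$.

For $i\notin J$, let $\mathcal M_i$ consist of the $(k-1)$-sets $T\subset V'$ with $T\cup\{r-t\}\notin\mathcal F_i$. For such $T$, shiftedness gives $T\cup\{x\}\notin\mathcal F_i$ for all $t$ values $x\in[r-t,r-1]$. Since $|\mathcal F_i|>\mathrm{Cov}(n)$, we get $t|\mathcal M_i|<\beta_i\binom{|V'|}k$. Hence
$$\langle\mathcal M_i\rangle_{V'}\le2r\beta_i/t=o(1).$$

Let $V=[r-t+1,n]$. Each $\mathcal F_i$ has more than $\binom{|V|}k-\binom{|V'|}k$ members inside $V$. Apply Lemma 13 to the restrictions to $V$ of the families indexed by $J$, with the $\mathcal M_i$ as tests. This serves $J$.

Let $R$ be the unused part of $V'$. Every $\mathcal M_i$ has density $o(1)$ on $R$, and
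$$|R|\ge n-s-tk=(k-1)(r-t)+(c_k+o(1))r .$$
Corollary 11, with uniformity $k-1$, gives disjoint $(k-1)$-sets $T_i\subset R$ with $T_i\notin\mathcal M_i$ for $i\notin J$. Add distinct vertices of $[r-t]$ to these $r-t$ sets. By shiftedness, this completes a rainbow matching.

### Case $j=2$: near the clique

Put $X=[rk-1]$ and $y_l=rk-l$. Let $\mathcal L_{i,l}$ be the link of $y_l$ in $\mathcal F_i$, and define
$$\delta_i=1-\langle\mathcal F_i\rangle_X,\qquad\beta_i=\langle\mathcal L_{i,0}\rangle_X .$$

Fix a nonempty $Y\subset[rk,n]$ with $|Y|\le k$. If $T\subset X$ and $T\cup Y\in\mathcal F_i$, then by shiftedness every $(k-1)$-subset of $X$ containing $T$ lies in $\mathcal L_{i,0}$. Passing to an upper shadow does not decrease density, so these sets $T$ have density at most $\beta_i$. Summing over $Y$ and using $|\mathcal F_i|>\mathrm{Cl}$ gives
$$\delta_i\,\mathrm{Cl}<|\mathcal F_i\cap E_2|\le\beta_i|E_2| .$$
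Now $|E_2|/\mathrm{Cl}=d_k/(1-d_k)+o(1)<0.59$. Hence $\beta_i>0$ and $\delta_i<0.59\beta_i$ for all $i$. Also $\delta_i\le2\varepsilon$ for non-exceptional $i$.

Put $q=\lceil\sqrt\varepsilon\,r\rceil+2$ and $V=[rk-q]$. For $1\le l<q$, let $\mathcal M_{i,l}=\binom V{k-1}\setminus\mathcal L_{i,l}$. Each member of $\mathcal M_{i,l}$ gives $l$ missing $k$-subsets of $X$, obtained by adding one of $y_1,\dots,y_l$. Therefore
$$\langle\mathcal M_{i,l}\rangle_V\le(1+o(1))\,r\delta_i/l\le0.6\,r\beta_i/l .\tag{17}$$

Relabel so that $[q]$ contains all exceptional indices and an index maximizing $\beta_i$, and so that $\beta_1\ge\dots\ge\beta_q$. For $i>q$, both $\mathcal M_{i,q-1}$ and $\binom Vk\setminus\mathcal F_i$ have density $o(1)$. Use these families as tests. Their densities are also $O(r\beta_1)$.

We first cover $y_0,\dots,y_{q-1}$ by members of $\mathcal F_1,\dots,\mathcal F_q$. Let $t\ge1$ be least such that $t=q$ or $\beta_{t+1}<1.5t/r$. For $i\le t$ we then have
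$$\langle\mathcal L_{i,0}\rangle_V\ge\beta_i\ge1.5(t-1)/r .$$
The $(k-1)$-sets meeting the first $t-1$ vertices have density at most $(t-1)/r$ on $V$. So the links $\mathcal L_{i,0}$ for $i\le t$, restricted to $V$, satisfy the hypothesis of Lemma 13 with uniformity $k-1$ and $\beta\ge\beta_1/3$.

Add the families $\mathcal M_{i,t}$ for $t<i\le q$ to the tests. By (17), their densities are $O(r\beta_1)$ and at most $0.9$. Lemma 13 gives disjoint sets $T_i\in\mathcal L_{i,0}$ inside $V$, for $i\le t$.

After these sets are removed, the links $\mathcal L_{i,t}$ for $t<i\le q$ still have density at least $0.09$. If $t<q$, apply Lemma 13 to them on the remaining vertices, with the same tests. This gives further disjoint sets $T_i\in\mathcal L_{i,t}$. By shiftedness, $T_i\cup\{y_{i-1}\}\in\mathcal F_i$ for every $i\le q$.

The unused part $R$ of $V$ has exactly $mk$ elements, where $m=r-q$. For $i>q$, both $\mathcal F_i$ and $\mathcal L_{i,q-1}$ have density $1-o(1)$ on $R$. Adjoin $\lceil0.4m\rceil$ artificial vertices to $R$. Let $\mathcal F_i^*$ consist of

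* the members of $\mathcal F_i$ inside $R$, and
* all sets $T\cup\{v\}$, where $v$ is artificial and $T\subset R$ lies in $\mathcal L_{i,q-1}$.

A random $k$-set contains two or more artificial vertices with probability at most $0.4^2/2+o(1)$. So each $\mathcal F_i^*$ has density at least $0.9$, and Corollary 11 gives a rainbow matching of these families.

Since $|R|=mk$, this matching leaves as many vertices of $R$ unused as it uses artificial vertices. Replace the artificial vertices by the unused ones. Every vertex of $R$ is smaller than $y_{q-1}$, so the resulting sets lie in the original families. This completes a rainbow matching.

Both cases contradict cross-dependence, and Theorem 1 is proved. ∎
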